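\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
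\newcommand{\hgt}{\operatorname{ht}}

\title[Gowers uniformity in thin Bohr sets]
{Gowers uniformity of the primes\\ in Bohr sets of density $X^{-1/4-c}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the M\"obius function, and the von Mangoldt function minus its Cram\'er model, have small $U^k$ norm on every Bohr set in $[1,X]$ of bounded rank and density at least $X^{-1/4-c}$ whose frequencies satisfy a minor arc condition. The order $k$ and the centre of the Bohr set are arbitrary, and only the small constant $c>0$ depends on $k$. This gives the expected number of solutions to linear systems of finite complexity in primes from such a set. In particular, we obtain an asymptotic formula for the primes with $\|\alpha_ip-\beta_i\|\leq X^{-1/(4d)-c}$ for $1\leq i\leq d$, when $1,\alpha_1,\ldots,\alpha_d$ are algebraic and linearly independent over $\mathbb Q$. For $d=1$ this passes Vaughan's exponent $1/4$. We also show that sequences such as $p^m\sin p$ are uniformly distributed modulo one.

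The main step is to show that the short arithmetic progressions occurring in a Type II sum over a Bohr set cannot concentrate on a small family.
\end{abstract}
\maketitle

\section{Statement of the result}

This paper concerns the Gowers norms of the von Mangoldt function $\Lambda$ and the M\"obius function $\mu$ on Bohr sets whose density is a negative power of their length. For $\alpha,\beta\in\R^d$ and $0<\eta\leq1/5$, the \emph{Bohr set} with frequency $\alpha$, centre $\beta$ and radius $\eta$ is
\[
 \cB=\cB(X,\eta;\alpha,\beta)=\{1\leq n\leq X\colon \|n\alpha-\beta\|\leq\eta\},
\]
where $\|\cdot\|$ is the distance to $\Z^d$ in the maximum norm. We compare $\Lambda$ with the \emph{Cram\'er model}
\[
 \Lambda_w(n)=\frac{W}{\varphi(W)}\1_{(n,W)=1},\qquad W=\prod_{p\leq w}p,\qquad w=\exp((\log X)^{1/10}).
\]
Writing $\cC$ for complex conjugation, we use the Gowers norms
\[
 \|f\|_{U^k(\Z)}^{2^k}=\sum_{n\in\Z,\ \bh\in\Z^k}\ \prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}f(n+\omega\cdot\bh),
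 \qquad
 \|f\|_{U^k(E)}=\frac{\|f\1_E\|_{U^k(\Z)}}{\|\1_E\|_{U^k(\Z)}},
\]
the latter for a finite nonempty set $E\subset\Z$.

Counting the primes in $\cB$ is a classical problem. For $d=1$, Vinogradov~\cite{Vin} treated $\eta=X^{-1/5+\eps}$ and Vaughan~\cite{Vau} treated $\eta=X^{-1/4+\eps}$. Sieve methods give lower bounds with the larger exponents $3/10$ (Harman~\cite{Har83}) and $9/28$ (Jia~\cite{Jia}), and with any exponent below $1/3$ when $\beta=0$ (Matom\"aki~\cite{Mat}). To our knowledge, $1/4$ has remained the limit for an asymptotic formula. For $d\geq2$ and algebraic $\alpha$, Balog and Friedlander~\cite{BF} and Harman~\cite{Har89} found primes with $\|p\alpha\|<p^{-\theta}$ for exponents $\theta$ of size $O(d^{-2})$.

The Gowers uniformity of the primes in $[1,X]$ is due to Green, Tao and Ziegler \cite{GT-linear,GT-Mobius,GTZ}. After a first quantification by Tao and Ter\"av\"ainen~\cite{TT}, the work of Leng~\cite{Leng} and Leng, Sah and Sawhney~\cite{LSS} gave
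\begin{equation}\label{eq:long}
 \|\mu\|_{U^k[X]}+\|\Lambda-\Lambda_w\|_{U^k[X]}\ll_{k,A}(\log X)^{-A}.
\end{equation}
Expanding $\1_\cB$ in a Fourier series transfers such a bound to $\cB$, but multiplies the $2^k$th power of the norm by about $\eta^{-d(k+1)}$. Degenerate cubes show that this power is $\gg1/X$ on $[1,X]$. Thus even an optimal form of \eqref{eq:long} would only reach the density $X^{-1/(k+1)}$ in this way. For short intervals, on the other hand, exponents independent of $k$ are known \cite{MSTT,MPPTW}.

We prove an estimate for Bohr sets whose range, for every $k$ and $d$, is slightly wider than Vaughan's.

\begin{theorem}[Uniformity in thin Bohr sets]\label{thm:main}
Let $k\geq2$ and $d\geq1$ be integers and let $\eps>0$. There is $c=c(k,d,\eps)>0$ for which the following is true when $X$ is large. Let $0<\eta\leq1/5$ satisfy
\begin{equation}\label{eq:density}
 \eta^d\geq X^{-1/4-c},
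\end{equation}
and let $\alpha\in\R^d$ satisfy
\begin{equation}\label{eq:minor}
 \|\bh\cdot\alpha\|\geq\frac{X^{\eps}}{\eta X}\qquad\text{for all }\bh\in\Z^d\text{ with }0<|\bh|\leq\frac{X^\eps}{\eta^2}.
\end{equation}
Then, for every $\beta\in\R^d$ and $A>0$, the set $\cB=\cB(X,\eta;\alpha,\beta)$ satisfies
\begin{equation}\label{eq:main}
 \|\mu\|_{U^k(\cB)}+\|\Lambda-\Lambda_w\|_{U^k(\cB)}\ll_{k,d,\eps,A}(\log X)^{-A}.
\end{equation}
\end{theorem}

Some condition such as \eqref{eq:minor} is needed, since otherwise $\cB$ can be empty. The value of $c$ given by the proof is very small. The implied constant is ineffective, as it is in \eqref{eq:long}.

\subsection{Applications and extensions}
The first application is the Green--Tao--Ziegler asymptotic for primes in thin Bohr sets.

\begin{theorem}[Linear equations]\label{thm:linear}
Let $\psi_1,\ldots,\psi_t\colon\Z^m\to\Z$ be affine-linear forms whose linear parts are nonzero, are pairwise non-proportional, and have no common zero in $\R^m\setminus\{0\}$. Assume \eqref{eq:density} and \eqref{eq:minor} with $c=c(t+1,d,\eps)$. Let $\Omega\subset[-X,X]^m$ be convex, let $\beta_1,\ldots,\beta_t\in\R^d$, and put
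\[
 \cR=\{\bn\in\Omega\cap\Z^m\colon\psi_i(\bn)\in\cB(X,\eta;\alpha,\beta_i)\text{ for }1\leq i\leq t\}.
\]
Then, for every $A>0$,
\[
 \sum_{\bn\in\cR}\prod_{i=1}^t\Lambda(\psi_i(\bn))
 =|\cR|\prod_p\Bigl(\E_{\bn\in\F_p^m}\prod_{i=1}^t\frac{p\1_{\psi_i(\bn)\neq0}}{p-1}\Bigr)+O\Bigl(\frac{(\eta^dX)^m}{(\log X)^A}\Bigr).
\]
The implied constant depends only on $d,\eps,A$ and the linear parts of the forms.
\end{theorem}

For example, a single Bohr set contains $\asymp(\eta^dX)^2$ progressions of any given length, so we obtain an asymptotic formula for those consisting of primes. The case of one form gives the following.

\begin{corollary}[Simultaneous approximation]\label{cor:count}
Let $d\geq1$. There is $c_d>0$ such that, if $1,\alpha_1,\ldots,\alpha_d$ are real algebraic numbers linearly independent over $\mathbb Q$, then
\[
 \sum_{\substack{n\leq X\\\|n\alpha-\beta\|\leq\eta}}\Lambda(n)=(2\eta)^dX\bigl(1+O_{\alpha,A}((\log X)^{-A})\bigr)
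\]
uniformly for $\beta\in\R^d$ and $X^{-1/(4d)-c_d}\leq\eta\leq1/5$. If $d=1$, the formula also holds for every irrational $\alpha$ when $X=q^{8/5}$ and $q$ is the denominator of a convergent to $\alpha$.
\end{corollary}

The last application concerns the oscillating sequences studied over the integers by Berend and Kolesnik~\cite{BK}. On a Bohr set of radius $X^{-\delta}$ these behave like polynomials of degree $\asymp1/\delta$. It is therefore essential here that the admissible $\delta$ does not tend to zero as $k$ grows.

\begin{theorem}[Oscillating sequences]\label{thm:osc}
Let $\alpha$ be irrational and not a Liouville number, let $P$ be a nonconstant real polynomial, and let $F\colon\R/\Z\to\R$ be nonconstant and real-analytic. Then $P(p)F(\alpha p)$ is uniformly distributed modulo one as $p$ runs through the primes.
\end{theorem}

As $\pi$ is not a Liouville number~\cite{Mahler}, this covers $p^m\sin p$ for all integers $m\geq1$. We do not treat Liouville numbers, for which one would also need uniformity in individual progressions of large modulus.

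\subsection{Outline of the proof}
Suppose for this sketch that $\eta^d$ is close to $X^{-1/4}$. Vaughan's identity reduces the theorem to bounding convolutions $f*g$ on $\cB$, where $g$ is supported on integers $b\asymp M$. For fixed $b$, the set of $a$ with $ab\in\cB$ is another Bohr set. When $M$ is somewhat below $X^{3/4}$, it is covered by progressions $a+u,a+2u,\ldots$ with $\|ub\alpha\|$ small. The Cauchy--Schwarz inequality bounds $\|f*g\|_{U^k(\cB)}$ by the average size of the Gowers norm of $f$ along these progressions. Control of Type II sums by Gowers norms was used in a different setting by Green and Sawhney~\cite{GS}. We then need three ingredients.

\emph{Ingredient (1): spreading.} If $M$ is somewhat above $X^{1/2}$, the pairs $(a,u)$ that arise as $b$ varies cannot concentrate on a small set (Proposition~\ref{prop:spread}). The uniformity of $f$ on a full interval therefore suffices. The obstruction to spreading is that many of the numbers $\bh\cdot\alpha$ could lie close to fractions with a common denominator. When $d$ is large, \eqref{eq:minor} does not exclude this for any single denominator. We bound it on average, using the fact that such a denominator divides all points in a large section of the Bohr set.

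\emph{Ingredient (2): inserting a prime factor.} The constant function $1$ differs from a normalised count of the prime divisors in $(y,2y]$ by a function whose Gowers norms save a power of $y$. This is a Gowers norm form of the Tur\'an--Kubilius approximation used by K\'atai~\cite{Katai}. If $f$ is a short divisor sum and $M$ is somewhat below $X^{1/2}$, it lets us move a prime factor from $f$ to $g$, and so increase $M$.

\emph{Ingredient (3): crossing the middle range.} Below the density $X^{-1/4}$ these two ranges of $M$ no longer meet. In the gap, the spreading estimate loses a small power of $X$. A high moment bound shows that the error made in inserting a prime is large on so few progressions that this loss is acceptable. One insertion of a larger prime then takes $M$ across the gap.

\section{Notation}

We write $[N]=\Z\cap[1,N]$, $\e(x)=e^{2\pi ix}$ and $\cL=\log X$. The symbol $\E$ denotes an average, $|\cdot|$ is the maximum norm on vectors, $\tau$ is the divisor function, and $*$ is Dirichlet convolution. Arithmetic functions vanish at integers $n\leq0$, and $f_{\leq y}$ and $f_{>y}$ are the restrictions of $f$ to $n\leq y$ and $n>y$.

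\emph{Sizes.} An arithmetic function, which may depend on $X$, is \emph{divisor-bounded} if $f(n)\ll(\tau(n)\cL)^{O(1)}$ for $n\leq X^2$. This property is preserved by convolution. A quantity is \emph{negligible} if it is $O_A(\cL^{-A})$ for every $A$. Implied constants may depend on $k,d,\eps,c$, on other fixed integer parameters, and on the constants in divisor bounds. The exponents written $O(1)$ never depend on $A$.

\emph{Standing assumptions.} We assume \eqref{eq:density} and \eqref{eq:minor} throughout. We may take $\eps\leq1/10$, since decreasing $\eps$ weakens \eqref{eq:minor}. The constant $c\leq\eps/4$ is small in terms of $k,d,\eps$, and $X$ is large. We set
\[
 T=X^c,\qquad Z=T^{2d+2},\qquad S=\eta^dX\geq X^{3/4}/T,
\]
and
\[
 \cB_0(t)=\{n\in\Z\colon|n|\leq tX,\ \|n\alpha\|\leq t\eta\},\qquad\cB^+=\cB+\cB_0(1).
\]

\section{Inputs from the geometry of numbers}

In this section we view $\cB$ as the set of points of a lattice in a box, and we count the multiples of an integer in it.

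\subsection{Lattice conventions}
Let $L$ be a lattice of rank $n=O(1)$ in a normed space, with successive minima $\lambda_1(L)\leq\cdots\leq\lambda_n(L)$, and let $L(t)$ be its set of points of norm at most $t$. We use three standard facts; see \cite[Chapter VIII]{Cassels} and \cite[Section 3.5]{TV}. The first is
\begin{equation}\label{eq:count}
 |L(t)|\asymp\prod_{i\leq n}\max(1,t/\lambda_i(L)).
\end{equation}
In particular $|L(Ct)|\ll C^n|L(t)|$ for $C\geq1$. Now suppose that $L$ has full rank, and let $V$ be the volume of the unit ball divided by the covolume of $L$. Minkowski's second theorem gives $\prod_i\lambda_i(L)\asymp1/V$. Hence
\begin{equation}\label{eq:volume}
 |L(t)|\gg t^nV,\qquad\text{and}\qquad|L(t)|\ll t^nV\ \text{ if $L(t)$ spans the space}.
\end{equation}
Finally, Mahler's theorem gives $\lambda_i(L)\lambda_{n+1-i}(L^*)\asymp1$ for the dual lattice with the dual norm, so that $|L(1)|\asymp V|L^*(1)|$. For $\gamma\in\R^D$ and $N,H\geq1$, this yields
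\begin{equation}\label{eq:duality}
 \#\{|x|\leq N\colon\|x\gamma\|\leq1/H\}\asymp\frac N{H^D}\,\#\{|\bh|\leq H\colon\|\bh\cdot\gamma\|\leq1/N\},
\end{equation}
where $x\in\Z$ and $\bh\in\Z^D$.

For the rest of the paper we put
\[
 Y=X/T,\qquad H=T/\eta,\qquad S_0=Y/H^d=ST^{-d-1},
\]
and we give $\R\times\R^d$ the norm $\max(|x|/Y,H|\theta|)$. The lattice
\[
 \Gamma_q=\{(x,\theta)\in q\Z\times\R^d\colon\theta-x\alpha\in\Z^d\}
\]
has covolume $q$. We write $\Gamma=\Gamma_1$ and $\lambda_i=\lambda_i(\Gamma)$, so that $\prod_i\lambda_i\asymp1/S_0$. For $t\leq1$, the first coordinate identifies $\Gamma_q(tT)$ with the multiples of $q$ in $\cB_0(t)$.

\begin{lemma}[Basic counts]\label{lem:basic}
The following statements hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $\lambda_{d+1}\ll T\eta X^{-\eps}$, and in particular $\lambda_{d+1}\leq1/H$.
\item Let $\mathcal K\subset(\R^{d+1})^m$ be convex with diameter $O(T)$, and let $q\leq X^\eps$. The number of points of $\Gamma^m\cap\mathcal K$ whose $m$ first coordinates lie in given classes modulo $q$ is $q^{-m}\operatorname{vol}(\mathcal K)+O(S^mX^{-\eps})$.
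\item For fixed $C$, the sum of $\tau(|n|)^C$ over nonzero $n\in\cB+\cB_0(C)$ is $\ll S\cL^{O(1)}$.
\item For fixed $s\geq1$, we have $\|\1_\cB\|_{U^s(\Z)}^{2^s}\asymp S^{s+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual of $\Gamma$ consists of the $(\xi,\bh)\in\R\times\Z^d$ with $\xi+\bh\cdot\alpha\in\Z$, and the dual norm is $\asymp\max(Y|\xi|,|\bh|/H)$. By \eqref{eq:minor}, each nonzero dual vector has norm $\gg X^\eps/(T\eta)$. Mahler's theorem gives (i).

By (i), the lattice $(q\Gamma)^m$ has a fundamental domain of diameter $O(qTX^{-\eps})$. The points within this distance of the boundary of $\mathcal K$ form a set of volume $O(qS^mX^{-\eps})$. Counting in each of the $q^{dm}$ relevant cosets gives (ii).

Landreau's inequality~\cite{Landreau} states that $\tau(n)^C\ll\sum_{q\mid n,\,q\leq n^{\eps/2}}\tau(q)^{O(1)}$. By (ii), each such $q$ has $O(S/q)$ multiples in $\cB+\cB_0(C)$, and (iii) follows.

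The upper bound in (iv) holds because every edge of a cube in $\cB$ lies in $\cB_0(2)$. For the lower bound, take a base point $n\in[X/3,2X/3]$ with $\|n\alpha-\beta\|\leq\eta/2$ and edges in $\cB_0(1/(4s))$.
\end{proof}

Since $\cB-\cB\subset\cB_0(2)$, part (iv) and the inequalities of Cauchy--Schwarz and H\"older give
\begin{equation}\label{eq:trivial}
 \|f\|_{U^s(\cB)}\ll\|f\|_{U^{s+1}(\cB)},\qquad\|f\|_{U^s(\cB)}^{2^s}\ll\E_{n\in\cB}|f(n)|^{2^s}.
\end{equation}
By (iii), a divisor-bounded $f$ for which $\E_{n\in\cB}|f(n)|$ is negligible therefore has negligible Gowers norms on $\cB$. The same is true on $[X]$.

\subsection{Multiples in a Bohr set}
The next lemma says that sublattices of deficient rank, attached to different moduli, cannot contain many points in total.

\begin{lemma}[Sublattices of deficient rank]\label{lem:mass}
Let $1\leq j\leq d$. For each $q$ in a set of positive integers, let $L_q\subset\Gamma_q$ be a lattice of rank at most $d+1-j$ with $\lambda_1(L_q)\leq1$. Then
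\[
 \sum_q\frac{|L_q(1)|}{(\lambda_1(L_q)+1/H)^j}\ll X^{o(1)}S_0.
\]
\end{lemma}

\begin{proof}
A nonzero point of $\Gamma(1)$ has nonzero first coordinate, so $\lambda_1(L_q)\geq1/Y$. It therefore suffices to consider the $q$ with $r/2<\lambda_1(L_q)\leq r$, for a single $r\leq1$. Each of them divides the first coordinate of a nonzero point of $\Gamma(r)$. By \eqref{eq:count} and the divisor bound, their number is
\[
 \ll X^{o(1)}S_0\prod_{i\leq d+1}\max(r,\lambda_i).
\]
On the other hand $\lambda_i(L_q)\geq\max(r/2,\lambda_i)$, so $|L_q(1)|\ll\prod_{i\leq d+1-j}\max(r,\lambda_i)^{-1}$. The product of these two bounds is $\ll X^{o(1)}S_0(r+1/H)^j$, by Lemma~\ref{lem:basic}(i).
\end{proof}

Let $\nu(q)=|\Gamma_q(T)|$. By taking differences, we see that any translate of $\cB_0(O(1))$, and in particular $\cB^+$, contains $O(\nu(q))$ multiples of $q$. We call $q$ \emph{regular} if $\Gamma_q(1)$ spans $\R^{d+1}$.

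\begin{lemma}[Regular moduli]\label{lem:regular}
If $q$ is regular, then $\nu(q)\ll S/q$, and $\nu(q\ell)\ll S/(qT)$ for all integers $\ell>T$. Moreover,
\[
 \sum_{\substack{q\leq X^{3/4}/Z\\q\textnormal{ not regular}}}\nu(q)\ll X^{o(1)}S/T.
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:volume}, and so is the second if $\Gamma_{q\ell}(T)$ spans. If it does not span, then \eqref{eq:count} and $\lambda_{d+1}(\Gamma_q)\leq1$ give
\[
 \nu(q\ell)\ll\prod_{i\leq d}T/\lambda_i(\Gamma_q)\ll T^dS_0/q=S/(qT).
\]

For an irregular $q\leq X^{3/4}/Z$, let $L_q$ be the lattice generated by $\Gamma_q(1)$. It has rank at most $d$, and $|L_q(1)|\gg S_0/q\geq T^d$. Hence $\lambda_1(L_q)\ll1/T$. Since $\nu(q)\ll T^{d+1}|L_q(1)|$ and $H\geq T$, the last claim follows from Lemma~\ref{lem:mass} with $j=1$.
\end{proof}

\section{A spreading estimate for short progressions}

In this section we prove Ingredient (1). We begin with the frequencies $\bh\cdot\alpha$ that are close to fractions.

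\begin{lemma}[Nearly rational frequencies]\label{lem:rational}
Let $1\leq Q\leq H^{2d}$, and put
\[
 G_q(Q)=\{\bh\in\Z^d\colon|\bh|\leq H,\ \|q\bh\cdot\alpha\|\leq Q/Y\}.
\]
Then $\sum_{q\leq Q}|G_q(Q)|^2\ll X^{o(1)}Q$.
\end{lemma}

\begin{proof}
The $q$ with $G_q(Q)=\{0\}$ contribute at most $Q$. Fix $1\leq j\leq d$, and consider a $q$ for which $G_q(Q)$ spans a space of dimension $j$. Write $G=|G_q(Q)|$, so that $G\ll H^j$.

\emph{A large section of the Bohr set.} For $\bh\in G_q(Q)$, choose $\xi_\bh\equiv q\bh\cdot\alpha\pmod1$ with $|\xi_\bh|\leq Q/Y$. The lattice
\[
 L_q=\{(x,\theta)\in\Gamma_q\colon\bh\cdot\theta=\xi_\bh x/q\text{ for all }\bh\in G_q(Q)\}
\]
has rank at most $d+1-j$. Suppose that $(aq,\theta)\in\Gamma_q$, with $|a|\leq Y/(4Q)$ and $|\theta|\leq1/(4dH)$. Then $\bh\cdot\theta-a\xi_\bh$ is an integer of absolute value at most $1/2$, so $(aq,\theta)\in L_q(1)$. Counting these points by \eqref{eq:count} and \eqref{eq:duality} gives
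\begin{equation}\label{eq:section}
 |L_q(1)|\gg GS_0/Q.
\end{equation}

\emph{Its shortest vector.} Since $H^d\leq X^{1/4}T^{d+1}$ and $c$ is small, we have $H^{4d-1}T\leq Y$. Thus $S_0/Q\geq H^{d-1}T$. Put $r=\lambda_1(L_q)$. As $L_q$ has rank at most $d$, the estimates \eqref{eq:count} and \eqref{eq:section} imply that $r\leq1$ and $r^d\ll1/(GH^{d-1})$. Consequently
\[
 Gr^j\ll G^{1-j/d}H^{-j(d-1)/d}\ll H^{-j(j-1)/d}\leq1.
\]
It follows that $G\ll(r+1/H)^{-j}$. Together with \eqref{eq:section}, this gives
\[
 G^2\ll\frac Q{S_0}\cdot\frac{|L_q(1)|}{(r+1/H)^j}.
\]
We sum over $q$ using Lemma~\ref{lem:mass}.
\end{proof}

For the remainder of the section, let
\begin{equation}\label{eq:Mrange}
 X^{1/3}\leq M\leq X^{3/4}/(2Z),\qquad N=3X/M,\qquad M'=M/T.
\end{equation}

\begin{lemma}[Homogeneous triples]\label{lem:triples}
The number of $(a,u,b)\in\Z^3$ with
\[
 |a|,|u|\leq N,\quad1\leq\gcd(a,u)\leq T,\quad0<|b|\leq M',\quad\|ab\alpha\|,\|ub\alpha\|\leq1/H
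\]
is $\ll X^{o(1)}N^2M'H^{-2d}$.
\end{lemma}

\begin{proof}
If $M'\leq H^{2d}$, we fix $b$ and apply \eqref{eq:duality} to $a$ and to $u$. Since $1/N\leq M'/Y$, the count is
\[
 \ll N^2H^{-2d}\sum_{b\leq M'}|G_b(M')|^2,
\]
and Lemma~\ref{lem:rational} applies.

If $M'>H^{2d}$, we instead fix $(a,u)$ and apply \eqref{eq:duality} to $b$, with $D=2d$. The count is then
\[
 \ll M'H^{-2d}\sum_{|\bh|,|\bh'|\leq H}\rho(\bh\cdot\alpha,\bh'\cdot\alpha),
\]
where $\rho(\phi,\phi')$ is the number of pairs $(a,u)$ in the stated range with $\|a\phi+u\phi'\|\leq1/M'$. We claim that
\begin{equation}\label{eq:rho}
 \rho(\phi,\phi')\ll T+\frac{N^2}{M'}+\frac{N^2}{\hgt(\phi,\phi')},\qquad
 \hgt(\phi,\phi')=\min_{q\in\N}\max(q,Y\|q\phi\|,Y\|q\phi'\|).
\end{equation}

To see this, consider all $(a,u,z)\in\Z^3$ with $|a|,|u|\leq N$ and $|a\phi+u\phi'-z|\leq1/M'$. If they span $\R^3$, there are $O(N^2/M')$ of them by \eqref{eq:volume}. If the pairs $(a,u)$ are collinear, at most $2T$ of these pairs have $1\leq\gcd(a,u)\leq T$. In the remaining case the triples span a plane $qz=va+v'u$, where $q\geq1$ and $\gcd(q,v,v')=1$. The pairs $(a,u)$ then span $\R^2$, lie in a sublattice of $\Z^2$ of index $q$, and satisfy
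\[
 |a|,|u|\leq N,\qquad|a(q\phi-v)+u(q\phi'-v')|\leq q/M'.
\]
With $\xi=\max(|q\phi-v|,|q\phi'-v'|)$, this region has area $\ll qN^2/\max(q,NM'\xi)$. Since $NM'\geq Y$, the claim follows from \eqref{eq:volume}.

Next, for every $Q\geq1$, the number of pairs $(\bh,\bh')$ with $\hgt(\bh\cdot\alpha,\bh'\cdot\alpha)\leq Q$ is $\ll X^{o(1)}Q$. This is trivial for $Q>H^{2d}$, and otherwise it follows from Lemma~\ref{lem:rational}. Summing \eqref{eq:rho} over dyadic ranges of the height therefore gives
\[
 \sum_{|\bh|,|\bh'|\leq H}\rho(\bh\cdot\alpha,\bh'\cdot\alpha)\ll H^{2d}T+X^{o(1)}N^2.
\]
Finally, $H^{2d}T\leq X^{1/2}T^{2d+3}\leq N^2$.
\end{proof}

\begin{proposition}[Spreading]\label{prop:spread}
Assume \eqref{eq:Mrange}, and let $\cE\subset\Z^2\cap[-N,N]^2$. The number of triples $(a,u,b)$ such that
\[
 (a,u)\in\cE,\qquad b\in(M,2M]\text{ is regular},\qquad ab\in\cB^+,\qquad ub\in\cB_0(1)
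\]
is
\[
 \ll\frac{S^2}M\left(\frac{|\cE|}{N^2}\Bigl(1+\frac{X^{1/2}Z}M\Bigr)+\frac{X^{o(1)}}T\right).
\]
\end{proposition}

\begin{proof}
\emph{Large common factors.} By Lemma~\ref{lem:regular}, each regular $b$ admits $O(S/M)$ values of $a$ and $O(S/M)$ values of $u$. The triples with $a=0$ thus number $O(S)$, which is $O(S^2/(MT))$. A nonzero $a$ has $X^{o(1)}$ divisors $\ell>T$, and for each of them there are $\nu(b\ell)\ll S/(MT)$ choices of $u$ divisible by $\ell$. We may therefore assume that $1\leq\gcd(a,u)\leq T$ throughout $\cE$.

\emph{The remaining pairs.} Let $m(a,u)$ be the number of $b$ that complete $(a,u)$ to a triple. Consider the lattice
\[
 L_{a,u}=\{(b,\theta,\theta')\in\Z\times\R^d\times\R^d\colon\theta-ab\alpha,\ \theta'-ub\alpha\in\Z^d\}
\]
of covolume $1$, with the norm $\max(|b|/M',H|\theta|,H|\theta'|)$. Taking differences gives $m(a,u)\leq|L_{a,u}(4T)|\ll|L_{a,u}(T)|$. If $L_{a,u}(T)$ spans, this is $O(M\eta^{2d})$ by \eqref{eq:volume}. If not, the last factor in \eqref{eq:count} equals $1$, and so $|L_{a,u}(T)|\ll T^{2d}|L_{a,u}(1)|$. In both cases
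\[
 m(a,u)\ll M\eta^{2d}+T^{2d}+T^{2d}\bigl(|L_{a,u}(1)|-1\bigr).
\]
We sum over $\cE$, applying Lemma~\ref{lem:triples} to the last term, and obtain
\[
 \sum_{(a,u)\in\cE}m(a,u)\ll|\cE|(M\eta^{2d}+T^{2d})+X^{o(1)}N^2M\eta^{2d}/T.
\]
This is the required bound, since $N^2M\eta^{2d}\asymp S^2/M$ and $T^{2d}\eta^{-2d}\leq X^{1/2}Z$.
\end{proof}

\section{Type I and Type II estimates in Bohr sets}

We now pass from Gowers norms on $\cB$ to Gowers norms along short progressions, and combine this with the preceding counts.

\subsection{Norms along short progressions}
Let $s\geq2$ be a fixed integer and let $2\leq K\leq X$ be an integer. For $f\colon\Z\to\C$ and $a,u\in\Z$, define $\|f\|_{a,u}\geq0$ by
\[
 \|f\|_{a,u}^{2^s}=\E_{\bt^0,\bt^1\in[K]^s}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f\bigl(a+(t_1^{\omega_1}+\cdots+t_s^{\omega_s})u\bigr).
\]
This is the box norm of $\bt\mapsto f(a+(t_1+\cdots+t_s)u)$. Box norms satisfy the triangle inequality. The box norm of a function also bounds its correlation with any product of $1$-bounded functions, each of which is independent of some variable \cite[Appendix B]{GT-linear}. We call the latter fact the \emph{box inequality}.

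As $s\geq2$, the box norm is unchanged on multiplying by $\e(\xi(t_1+\cdots+t_s))$. Fourier inversion then shows that restricting $t_1+\cdots+t_s$ to an interval increases it by a factor of at most $O(\cL)$.

\begin{lemma}[Reduction to progressions]\label{lem:reduction}
Let $f$ and $g$ be divisor-bounded, with $g$ supported on $[S]$, and let $0<\delta\leq1$. For each $b$ in the support of $g$, let $\cU_b$ be a nonempty set of integers $u$ with $ub\in\cB_0(1/(sK))$. To each triple $(a,u,b)$ with $g(b)\neq0$, $u\in\cU_b$ and $ab\in\cB^+$, assign the weight $1/(S|\cU_b|)$. Suppose that the triples with $\|f\|_{a,u}>\delta$ have total weight $\ll\delta\cL^{O(1)}$. Then, for every interval $I$,
\[
 \|(f*g)\1_I\|_{U^s(\cB)}\ll\delta^{2^{-2s-1}}\cL^{O(1)}.
\]
The statement remains true with $\cB$, $\cB_0(t)$ and $S$ replaced by $[N]$, $\Z\cap[-tN,tN]$ and $N$, for any $1\leq N\leq X$.
\end{lemma}

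\begin{proof}\emph{Truncation.} Put $F=(f*g)\1_{\cB\cap I}$ and $F^*=F\1_{|F|\leq\Delta}$, with $\Delta\geq1$ to be chosen. We have $|F-F^*|\leq|F|^2/\Delta$, and each point of $\cB$ is a given vertex of $O(S^s)$ cubes in $\cB$. By H\"older's inequality and Lemma~\ref{lem:basic}(iii),
\[
 \|F\|_{U^s(\Z)}^{2^s}=\sum_bg(b)\sum_{a,\bh}f(a)\1_{\cB\cap I}(ab)\prod_{\omega\neq0}\cC^{|\omega|}F^*(ab+\omega\cdot\bh)+O(S^{s+1}\cL^{O(1)}/\Delta).
\]

\emph{Shifting.} For $u\in\cU_b$ and $\bt\in[K]^s$, replace $a$ by $a+(t_1+\cdots+t_s)u$ and each $h_j$ by $h_j-t_jub$. We then average over $u$ and $\bt$. Only terms with $ab\in\cB^+$ and $\bh\in\cB_0(3)^s$ contribute. The factor indexed by $\omega$ is independent of $t_j$ whenever $\omega_j=1$. Moreover $sK\|ub\alpha\|\leq\eta\leq1/5$, so the factor $\1_{\cB\cap I}$ restricts $t_1+\cdots+t_s$ to an interval. The box inequality gives
\[
 \|F\|_{U^s(\cB)}^{2^s}\ll\cL^{O(1)}\bigl(\Delta^{-1}+\Delta^{2^s-1}\Sigma\bigr),
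\]
where $\Sigma$ is the weighted sum of $|g(b)|\,\|f\|_{a,u}$ over all triples.

\emph{Bounding $\Sigma$.} The weighted sum of $|g(b)|$ is $\ll\cL^{O(1)}$. For $a\neq0$ this follows from Lemma~\ref{lem:basic}(iii), and for $a=0$ from $b\leq S$. By H\"older's inequality, the weighted sum of $(|g(b)|\,\|f\|_{a,u})^{2^s}$ is at most
\[
 \frac1S\sum_{\substack{a,b\geq1\\ab\in\cB+\cB_0(2)}}|f(a)g(b)|^{2^s}\ll\cL^{O(1)}.
\]
We use the first bound when $\|f\|_{a,u}\leq\delta$, and the second with H\"older's inequality otherwise. This gives $\Sigma\ll\delta^{1/2}\cL^{O(1)}$, and the choice $\Delta=\delta^{-2^{-s-1}}$ finishes the proof. The argument for $[N]$ is identical.
\end{proof}

\begin{lemma}[Few nonuniform progressions]\label{lem:lines}
Let $r\geq1$ be a fixed integer, put $J=2^{s+2}r$, and let $K\leq N\leq3X$. If $f$ is divisor-bounded and $\|f\|_{U^J[N]}\leq K^{-2r}$, then
\[
 \#\bigl\{(a,u)\colon|a|\leq N,\ |u|\leq N/K,\ \|f_{\leq N}\|_{a,u}>K^{-2^{-s-2}}\bigr\}\ll N^2K^{-r}\cL^{O(1)}.
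\]
\end{lemma}

\begin{proof}
Choose a prime $p\asymp N$ with $p>2(s+2)N$, and regard $f_{\leq N}$ as a function $f$ on $\F_p$. This does not alter the norms along the progressions in question. By Markov's inequality, it suffices to prove that
\begin{equation}\label{eq:moment}
 \E_{a,u\in\F_p}\|f\|_{a,u}^J\ll K^{-2r}\cL^{O(1)}.
\end{equation}
We use the generalised von Neumann inequality in the form
\begin{equation}\label{eq:gvn}
 \Bigl|\E_{a,u\in\F_p}\prod_{i=1}^nf_i(a+\sigma_iu)\Bigr|\leq\|f_1\|_{U^{n-1}(\F_p)}\prod_{i=2}^n\|f_i\|_{L^{2^{n-1}}(\F_p)},
\end{equation}
valid for $n\geq2$ and distinct $\sigma_i\in\F_p$. This follows by the usual induction on $n$. One removes $f_n$ by Cauchy--Schwarz, and uses that the $L^q$ norm of $f_i(\cdot+h)\overline{f_i}$ is at most $\|f_i\|_{L^{2q}}^2$.

Expanding \eqref{eq:moment} introduces $4r$ independent blocks of variables $(\bt^0,\bt^1)$. It also introduces $J$ multipliers $\sigma_{l,\omega}$ of $u$, indexed by a block $l$ and a vertex $\omega$. These are integers in $[1,sK]$, so distinct multipliers are distinct in $\F_p$. Suppose that some value occurs exactly once among them. After grouping equal multipliers, \eqref{eq:gvn} bounds the average over $a,u$ by $O(\|f\|_{U^J[N]}\cL^{O(1)})$. In every case this average is $\ll\cL^{O(1)}$.

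If no value occurs exactly once, then for each $l$ there is an equation $\sigma_{l,0}=\sigma_{l',\omega}$ with $(l',\omega)\neq(l,0)$. There are $O(1)$ possible systems of such equations. Every block occurs in the system, while each equation involves at most two blocks. The system therefore has rank at least $2r$, and it holds with probability at most $K^{-2r}$. This proves \eqref{eq:moment}.
\end{proof}

\begin{lemma}[Convolutions on an interval]\label{lem:ideal}
Let $f$ and $g$ be divisor-bounded, let $K\leq V\leq N\leq X$, and let $g$ be supported on $[N/V]$. Put $J=2^{s+3}$. If $\|f\|_{U^J[N']}\leq K^{-4}$ for all $V\leq N'\leq3N$, then
\[
 \|f*g\|_{U^s[N]}\ll K^{-2^{-3s-3}}\cL^{O(1)}.
\]
\end{lemma}

\begin{proof}
We use the interval case of Lemma~\ref{lem:reduction}, with $\delta=K^{-2^{-s-2}}$ and $\cU_b=\{u\colon|u|\leq N/(sKb)\}$. For a given $b$, each triple has weight $O(Kb/N^2)$, and only the values of $f$ up to $3N/b$ are involved. By Lemma~\ref{lem:lines} with $r=2$, the number of triples with $\|f\|_{a,u}>\delta$ is $\ll(N/b)^2K^{-2}\cL^{O(1)}$. Summing over $b$ gives total weight $\ll K^{-1}\cL^{O(1)}$.
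\end{proof}

\subsection{The Type I case}
For $2\leq y\leq X$, let $\gamma_y$ be the indicator function of the primes in $(y,2y]$, divided by $\sum_{y<p\leq2y}1/p$. Thus $\gamma_y\ll\cL$. We define
\begin{equation}\label{eq:insertion}
 E_y=1-\gamma_y*1.
\end{equation}
For $n\geq1$ we have $E_y(n)=-\sum_p\gamma_y(p)\chi_p(n)$, where $\chi_p(n)=\1_{p\mid n}-1/p$.

\begin{lemma}[Uniformity of the insertion error]\label{lem:insertion}
If $N\geq y^{2^{s+2}}$, then $\|E_y\|_{U^s[N]}\ll y^{-2^{-s}}\cL^{O(1)}$. The same bound holds for $\|E_y\|_{a,u}$, provided that $K\geq y^{2^{s+2}}$, $0<|u|\leq X$, and no prime in $(y,2y]$ divides $\gcd(a,u)$.
\end{lemma}

\begin{proof}
Expanding the $2^s$th power of the first norm gives a sum over tuples of primes $(p_\omega)$. In each term we replace the average over $(n,\bh)$ by the complete average modulo $\prod_\omega p_\omega$. The total error is $\ll y^{2^{s+1}}\cL^{O(1)}/N$.

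The complete average factorises over the distinct primes $p$ of the tuple. The factor at $p$ vanishes if $p$ occurs only once. Otherwise it is $O(p^{-2})$, because any two vertices of a cube are independent modulo $p$, and $\E|\chi_p|\leq2/p$. There are $O(y^j)$ tuples containing exactly $j$ distinct primes, so the sum is $\ll y^{-1}\cL^{O(1)}$.

For the second norm, we extend the formula for $E_y$ to all of $\Z$ at the cost of a factor $O(\cL)$. Each of the $O(\cL)$ primes $p\in(y,2y]$ dividing $u$ has $\chi_p=-1/p$ along the progression, so these can be discarded by the triangle inequality. The preceding calculation applies to the other primes, with $K$ in place of $N$.
\end{proof}

\begin{proposition}[Type I estimate]\label{prop:typeI}
Let $y=T^{2^{-k-2}}$, and let $g$ be divisor-bounded and supported on $[X^{3/4}/Z^2]$. Then $\|(E_y*g)\1_I\|_{U^k(\cB)}$ is negligible, uniformly over intervals $I$.
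\end{proposition}

\begin{proof}
Take $s=k$ and $K=\lceil T\rceil$. For $b\leq X^{3/4}/Z^2$, the bound \eqref{eq:volume} gives $|\Gamma_b(T/(kK))|\gg S_0/b\geq Z$. Hence there is an integer $u_b\neq0$ with $u_bb\in\cB_0(1/(kK))$.

We apply Lemma~\ref{lem:reduction} with $\cU_b=\{u_b\}$ and $\delta=y^{-2^{-k-1}}$. By Lemma~\ref{lem:insertion}, the inequality $\|E_y\|_{a,u_b}>\delta$ forces a prime $p\in(y,2y]$ to divide both $a$ and $u_b$. Since $bp\leq X^{3/4}/Z$, Lemma~\ref{lem:regular} bounds the total weight of these triples by
\[
 \ll\frac1S\sum_b\sum_{\substack{y<p\leq2y\\p\mid u_b}}\nu(bp)\ll\frac{\cL^2}y+\frac{X^{o(1)}}T\ll\delta.\qedhere
\]
\end{proof}

\subsection{The Type II case}

\begin{proposition}[Type II estimate]\label{prop:typeII}
Assume \eqref{eq:Mrange}. Let $f$ and $g$ be divisor-bounded, with $g$ supported on $(M,2M]$. Let $r\geq1$ be a fixed integer and put $J=2^{k+2}r$. Suppose that an integer $2\leq K\leq T^{1/(d+3)}$ satisfies
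\[
 K^{r-d-2}\geq1+X^{1/2}Z/M,\qquad\|f\|_{U^J[N]}\leq K^{-2r}.
\]
Then, for every interval $I$,
\[
 \|(f*g)\1_I\|_{U^k(\cB)}\ll K^{-2^{-3k-3}}\cL^{O(1)}.
\]
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:reduction} with $s=k$, $\delta=K^{-2^{-k-2}}$ and $\cU_b=\{u\colon ub\in\cB_0(1/(kK))\}$. By \eqref{eq:volume} we have $|\cU_b|\gg SK^{-d-1}/M$, so every triple has weight $O(MK^{d+1}/S^2)$. The triples with $b$ irregular have total weight $\ll X^{o(1)}/T$ by Lemma~\ref{lem:regular}.

All triples satisfy $|a|\leq N$ and $|u|\leq N/K$, and involve only the values of $f$ up to $N$. By Lemma~\ref{lem:lines}, the pairs with $\|f\|_{a,u}>\delta$ lie in a set $\cE$ of size $\ll N^2K^{-r}\cL^{O(1)}$. Proposition~\ref{prop:spread} now bounds the weight of the corresponding triples with $b$ regular by
\[
 \ll K^{d+1}\left(K^{-r}\cL^{O(1)}\Bigl(1+\frac{X^{1/2}Z}M\Bigr)+\frac{X^{o(1)}}T\right)\ll K^{-1}\cL^{O(1)}.\qedhere
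\]
\end{proof}

\section{Model functions and short divisor sums}

In this section we identify the short divisor sums that will occur in the decomposition of $\mu$ and $\Lambda$. We then transfer their uniformity from intervals to $\cB$. Throughout, we set
\[
 R=\exp(\sqrt{\log X}),\qquad U=2X^{1/4}Z,\qquad\mu'(n)=-\mu(n)\log n,
\]
so that $\Lambda=\mu'*1$. We call $f$ \emph{uniform on intervals} if, for each fixed $s$, the norm $\|f\|_{U^s[N]}$ is negligible uniformly for $X^{1/4}\leq N\leq X$.

\subsection{Model functions}
Our only input from higher order Fourier analysis is \eqref{eq:long}. The corresponding estimates with Siegel-corrected models are proved in \cite[Section 5]{Leng}. By \cite[Theorem 2.5]{TT}, the corrections are bounded by a negative power of the exceptional conductor, and Siegel's theorem then gives \eqref{eq:long}.

Let $\zeta^\pm$ be the weights in the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, of level $R$, for the primes $p\leq w$. They are bounded by $1$ and supported on the divisors of $W$ in $[R]$. Put $\Lambda^\pm=(W/\varphi(W))\,\zeta^\pm*1$. Then
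\[
 \Lambda^-\leq\Lambda_w\leq\Lambda^+,\qquad\frac W{\varphi(W)}\sum_q\frac{\zeta^+(q)-\zeta^-(q)}q\ll\exp\Bigl(-\frac{\log R}{\log w}\Bigr).
\]
It follows that $\Lambda^+-\Lambda_w\geq0$ has negligible mean over $\Z/W\Z$ and over $[X]$. By Lemma~\ref{lem:basic}(ii), the same holds over $\cB$. The remark after \eqref{eq:trivial} shows that
\begin{equation}\label{eq:sieve}
 \|\Lambda^+-\Lambda_w\|_{U^s[X]}\quad\text{and}\quad\|\Lambda^+-\Lambda_w\|_{U^s(\cB)}\quad\text{are negligible}.
\end{equation}

\begin{lemma}[Two uniform divisor sums]\label{lem:models}
The functions $\mu_{\leq U}*1$ and $\mu'_{\leq U}*1-\Lambda^+$ are uniform on intervals.
\end{lemma}

\begin{proof}
Let $V\in\{R,U\}$. By \eqref{eq:long}, the triangle inequality and partial summation, the Gowers norms of $\mu_{>V}$ and $\mu'_{>V}$ on $[N']$ are negligible for $V\leq N'\leq3X$. We apply Lemma~\ref{lem:ideal} with $g=\1_{[N/V]}$ and $K=\lceil\cL^A\rceil$, for arbitrary $A$. This shows that $\mu_{>V}*1$ and $\mu'_{>V}*1$, which vanish on $[V]$, are uniform on intervals. The first claim follows, since $\mu_{\leq U}*1=\1_{\{1\}}-\mu_{>U}*1$.

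For the second claim, it now suffices to treat $f=\mu'_{\leq R}*1-\Lambda^+$. We have
\[
 f=(\Lambda-\Lambda_w)-\mu'_{>R}*1-(\Lambda^+-\Lambda_w),
\]
so $\|f\|_{U^s[X]}$ is negligible by \eqref{eq:long} and \eqref{eq:sieve}. But $f$ is a sum over divisors of size at most $R$. Expanding the norm and counting lattice points in residue classes shows that $\|f\|_{U^s[N]}^{2^s}$ is independent of $N$ up to an error $O(R^{O(1)}/N)$. This error is negligible for $N\geq X^{1/4}$.
\end{proof}

\subsection{Inserting prime factors}

\begin{proposition}[Transfer to Bohr sets]\label{prop:transfer}
Let $\kappa$ and $g$ be divisor-bounded and supported on $[U]$ and $[X/U]$ respectively. If $f=\kappa*1$ is uniform on intervals, then $\|(f*g)\1_I\|_{U^k(\cB)}$ is negligible, uniformly over intervals $I$.
\end{proposition}

\begin{proof}
By the triangle inequality, we may assume that $g$ is supported on $(M,2M]$ with $1/2\leq M\leq X^{3/4}/(2Z)$. We treat every such $g$. By \eqref{eq:insertion}, for each $y$ we have
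\begin{equation}\label{eq:move}
 f*g=\kappa*E_y*g+f*(\gamma_y*g),
\end{equation}
and $\gamma_y*g$ is divisor-bounded and supported on $(My,4My]$.

\emph{The range $M\geq X^{1/2}Z$.} We apply Proposition~\ref{prop:typeII} with $r=d+3$ and $K=\lceil\cL^A\rceil$. Its hypotheses hold for every fixed $A$, because $f$ is uniform on intervals. This gives the claim.

\emph{The range $X^{1/2}Z^{-4}\leq M<X^{1/2}Z$.} We set
\[
 r=d+2+11(d+1)(d+3),\qquad J=2^{k+2}r,\qquad J'=2^{J+3},\qquad y=X^{2^{-J'-5}}.
\]
These quantities do not depend on $c$. Lemma~\ref{lem:insertion} gives
\[
 \|E_y\|_{U^{J'}[N']}\ll y^{-2^{-J'}}\cL^{O(1)}\qquad\text{for }N'\geq X^{1/5}.
\]
Let $N=3X/M$. For small $c$ we have $N/U\geq X^{1/5}$. Lemma~\ref{lem:ideal}, with $s=J$ and $V=X^{1/5}$, therefore gives
\[
 \|E_y*\kappa\|_{U^J[N]}\leq X^{-\sigma}
\]
for some $\sigma>0$ depending only on $k$ and $d$.

Now take $K=\lfloor T^{1/(d+3)}\rfloor$. Then
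\[
 K^{r-d-2}\geq2Z^5\geq1+X^{1/2}Z/M,
\]
and $X^{-\sigma}\leq K^{-2r}$ if $c$ is small in terms of $k$ and $d$. Proposition~\ref{prop:typeII}, applied to $E_y*\kappa$ and $g$, shows that the first term on the right of \eqref{eq:move} makes a negligible contribution. For small $c$ we also have $y\geq Z^5$ and $2My\leq X^{3/4}/(2Z)$. The second term thus splits into two pieces, both belonging to the first range.

\emph{The range $M<X^{1/2}Z^{-4}$.} Here we use \eqref{eq:move} with $y=T^{2^{-k-2}}$. The function $\kappa*g$ is supported on $[4X^{3/4}/Z^3]$, so the first term is handled by Proposition~\ref{prop:typeI}. The second term splits into two pieces of the original form, with $M$ replaced by $My$ and $2My$. Since $y$ is a fixed power of $X$ and $2y\leq Z$, a bounded number of repetitions brings every piece into the second range. The resulting coefficients are still divisor-bounded.
\end{proof}

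\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f=\mu_{\leq U}*1$. The function $\1_{\{1\}}-f=\mu_{>U}*1$ vanishes on $[U]$. Its convolutions with $\mu$ and $\Lambda$ are $\mu_{>U}$ and $\mu_{>U}*\log$. We also have $\mu_{\leq U}*\log=f\log+\mu'_{\leq U}*1$. These facts give Vaughan's identities on $[X]$ in the form
\begin{align*}
 \mu&=\mu_{\leq U}+\mu_{\leq X/U}-f*\mu_{\leq X/U},\\
 \Lambda-\Lambda^+&=(\mu'_{\leq U}*1-\Lambda^+)+f\log+\Lambda_{\leq X/U}-f*\Lambda_{\leq X/U}.
\end{align*}
The three terms supported on $[X/U]$ have negligible norm by \eqref{eq:trivial}, since $X/U\leq S/T$. All the other terms are covered by Lemma~\ref{lem:models} and Proposition~\ref{prop:transfer}. For $\mu'_{\leq U}*1-\Lambda^+$ and $f\log$ we take $g=\1_{\{1\}}$, and in the latter case we first write $\log n=\int_1^X\1_{n>y}\,\mathrm dy/y$. We conclude that
\begin{equation}\label{eq:withI}
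 \|\mu\1_I\|_{U^k(\cB)}+\|(\Lambda-\Lambda^+)\1_I\|_{U^k(\cB)}\quad\text{is negligible}
\end{equation}
uniformly over intervals $I$. In view of \eqref{eq:sieve}, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Write $\cB_i=\cB(X,\eta;\alpha,\beta_i)$, and let $\dot\psi_i$ be the linear part of $\psi_i$.

\emph{The range of summation.} Lift $\bn$ to the point of $\Gamma^m$ whose $\theta$-coordinates lie in $[0,1)$. The conditions $\|\psi_i(\bn)\alpha-\beta_i\|\leq\eta$ split into $O(1)$ disjoint systems of linear inequalities for these coordinates. As the $\dot\psi_i$ have no common zero, each system confines them to a set of width $O(\eta)$. Thus $\cR$ is a disjoint union of $O(1)$ sets of the kind in Lemma~\ref{lem:basic}(ii).

That lemma shows that $\cR$ has $O(S^m)$ points, of which $O(S^{m-1})$ give any one value of $\psi_i$. If $\delta$ is a fixed negative power of $\cL$, it also shows that $O((\delta S)^m)$ of the points lie in any cube of side $\delta X$. These bounds persist when $\Omega$ is replaced by $[-O(X),O(X)]^m$ and each $\cB_i$ by $\cB_i+\cB_0(O(1))$.

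\emph{Control by Gowers norms.} Let $f_i$ be divisor-bounded and supported on $\cB_i$, and suppose that $\|f_1\|_{U^{t+1}(\cB_1)}$ is negligible. We claim that
\[
 \Theta=S^{-m}\sum_{\bn\in\Omega\cap\Z^m}\prod_{i=1}^tf_i(\psi_i(\bn))
\]
is negligible. Let $\delta=\cL^{-A}$. Truncating $f_2,\ldots,f_t$ at $1/\delta$ changes $\Theta$ by $O(\delta\cL^{O(1)})$, by H\"older's inequality.

Choose bounded vectors $\mathbf v_1,\ldots,\mathbf v_t\in\Z^m$ with $c_j=\dot\psi_1(\mathbf v_j)\neq0$ for all $j$, and with $\dot\psi_j(\mathbf v_j)=0$ for $j\geq2$. Shift $\bn$ by $\sum_jh_j\mathbf v_j$, and average over $h_j\in\cB_0(\delta)$. The boundary of $\Omega$ meets $O(\delta^{1-m})$ cubes of a grid of side $\delta X$. We may therefore leave the cutoff to $\Omega$ unshifted, at a cost of $O(\delta^{1/2}\cL^{O(1)})$ by Cauchy--Schwarz. The box inequality and H\"older's inequality then give
\[
 \Theta\ll\delta^{1/2}\cL^{O(1)}+\delta^{-t}\biggl(\frac1S\sum_{\mathbf y\in\Z^t}\prod_{j=1}^t\pi_j(y_j)\sum_{x\in\Z}\prod_{\omega\in\{0,1\}^t}\cC^{|\omega|}f_1(x+\omega\cdot\mathbf y)\biggr)^{2^{-t}},
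\]
where $\pi_j$ is the distribution of $c_j(h-h')$ for independent $h,h'\in\cB_0(\delta)$. We have $\sum_y\pi_j(y)^2\ll\delta^{-d-1}/S$. Cauchy--Schwarz in $\mathbf y$ thus bounds the last term by $O(\delta^{-O(1)}\|f_1\|_{U^{t+1}(\cB_1)})$. Since $A$ is arbitrary, the claim follows.

\emph{The main term.} By the claim and \eqref{eq:withI}, we may replace each $\Lambda$ in turn by $\Lambda^+$. Expanding the divisor sums and using Lemma~\ref{lem:basic}(ii), we get
\[
 \sum_{\bn\in\cR}\prod_i\Lambda^+(\psi_i(\bn))=|\cR|\,\E_{\bn\in(\Z/W\Z)^m}\prod_i\Lambda^+(\psi_i(\bn))+O(R^{O(1)}S^mX^{-\eps}).
\]
On $\Z/W\Z$, the function $\Lambda^+-\Lambda_w\geq0$ has negligible mean, and $\Lambda^+$ has moments $\ll\cL^{O(1)}$. Each $\psi_i(\bn)$ takes any given value modulo $W$ with probability $O(1/W)$. So we may replace $\Lambda^+$ by $\Lambda_w$ in the average, with a negligible error. The average then equals the product of the local factors at $p\leq w$. The remaining local factors are $1+O(p^{-2})$, and this completes the proof.
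\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
We take $\eps=1/(10d)$ and $c_d$ small. In the algebraic case, Schmidt's theorem~\cite{Schmidt} gives $\|\bh\cdot\alpha\|\gg_{\alpha,\sigma}|\bh|^{-d-\sigma}$ for all $\bh\neq0$ and $\sigma>0$. This implies \eqref{eq:minor} for large $X$, because
\[
 \frac{2d+1}{4d}+(d+1)\eps\leq\frac{19}{20}.
\]
In the second case we have $\|h\alpha\|\geq1/(2q)$ for $0<h<q=X^{5/8}$, which again implies \eqref{eq:minor}. We now apply Theorem~\ref{thm:linear} to the single form $\psi_1(n)=n$, and evaluate $|\cB|$ by Lemma~\ref{lem:basic}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Let $D=\deg P$, and choose $\omega\geq1$ such that $\|h\alpha\|\gg h^{-\omega}$ for $h\in\N$. By Weyl's criterion, applied with integer multiples of $P$, it suffices to show that
\[
 \sum_{n\leq X}\Lambda(n)\e(\Phi(n))=o(X),\qquad\Phi(n)=P(n)F(\alpha n).
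\]
Put $j_0=\lceil20\omega D\rceil+2$, and fix a small $\sigma>0$. Let $E\subset\R/\Z$ be the finite union of arcs on which $|F^{(j)}|\geq\sigma$ for all $2\leq j\leq j_0$. Its measure tends to $1$ as $\sigma\to0$, and $\alpha p$ is equidistributed by Vinogradov's theorem. We may therefore restrict $n$ to the set $\mathcal A=\{\sigma X<n\leq X\colon\alpha n\in E\}$.

\emph{Passing to the model.} Let $\eta=X^{-1/(4\omega+2)}$. Then \eqref{eq:minor} holds for some $\eps>0$, and \eqref{eq:density} holds for every $k$. By Lemma~\ref{lem:basic}(ii), all but $O(\eta X)$ elements of $\mathcal A$ can be partitioned into $O(1/\eta)$ sets of the form $\cB(X,\eta;\alpha,\beta)\cap(\sigma X,X]$.

On such a Bohr set, let $\theta(n)\in[-\eta,\eta]$ be the representative of $\alpha n-\beta$. Taylor's theorem gives $\Phi(n)=\Pi(n,\theta(n))+O(1/X)$, where $\Pi$ is a polynomial of degree less than some $k=k(D,\omega)$. Since $\eta<1/4$, the function $\theta$ is affine on every cube contained in $\cB$. Multiplication by $\e(\Pi(n,\theta(n)))$ therefore preserves the $U^k(\cB)$ norm. By \eqref{eq:trivial} and \eqref{eq:withI}, we may replace $\Lambda$ by $\Lambda^+$. As $R=X^{o(1)}$, it remains to prove that
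\begin{equation}\label{eq:osc}
 \sum_{n\in\mathcal A,\ q\mid n}\e(\Phi(n))\ll X^{1-c'}\qquad\text{for }q\leq R,
\end{equation}
with some $c'>0$.

\emph{The model sum.} Dirichlet's theorem provides $v_0\leq X^{1/(10\omega)}$ with $\|v_0\alpha\|\leq X^{-1/(10\omega)}$. Put $v=qv_0$, and let $\vartheta$ be the representative of $v\alpha$ nearest to zero. Then
\[
 X^{-1/10}\ll|\vartheta|\leq X^{-1/(20\omega)}.
\]
Hence there is $2\leq j\leq j_0$ for which $\lambda=X^D|\vartheta|^j$ lies in $[|\vartheta|^{3/2},|\vartheta|^{1/2}]$.

We replace $n$ by $n+tv$ in \eqref{eq:osc} and average over $t\in[K]$, where $K=\lfloor|\vartheta|^{-4/5}\rfloor$. Leaving the cutoff to $\mathcal A$ unshifted costs $O(Kv+X\eta+X|\vartheta|^{1/5})$. For $n\in\mathcal A$, the $j$th derivative of
\[
 t\longmapsto P(n+tv)F(\alpha n+t\vartheta)
\]
has absolute value $\asymp_\sigma\lambda$ on $[0,K]$, because $K|\vartheta|=o(1)$ and $v/X=o(|\vartheta|)$. By van der Corput's estimate \cite[Theorem 5.13]{Titchmarsh}, the average over $t$ is
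\[
 \ll_\sigma\bigl(\lambda+K^{-2}\lambda^{-1}\bigr)^{1/(2^j-2)}\ll|\vartheta|^{1/(10\cdot2^{j_0})}.
\]
This proves \eqref{eq:osc}, and with it the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} A. Balog and J. Friedlander, \emph{Simultaneous Diophantine approximation using primes}, Bull. London Math. Soc. \textbf{20} (1988), 289--292.

\bibitem{BK} D. Berend and G. Kolesnik, \emph{Distribution modulo $1$ of some oscillating sequences}, Israel J. Math. \textbf{71} (1990), 161--179.

\bibitem{Cassels} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GT-linear} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem{GT-Mobius} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. (2) \textbf{175} (2012), 541--566.

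\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. (2) \textbf{176} (2012), 1231--1372.

\bibitem{Har83} G. Harman, \emph{On the distribution of $\alpha p$ modulo one}, J. London Math. Soc. (2) \textbf{27} (1983), 9--18.

\bibitem{Har89} G. Harman, \emph{Simultaneous Diophantine approximation with primes}, J. London Math. Soc. (2) \textbf{39} (1989), 405--413.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{Jia} C. Jia, \emph{On the distribution of $\alpha p$ modulo one (II)}, Sci. China Ser. A \textbf{43} (2000), 703--721.

\bibitem{Katai} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{Landreau} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

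\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{Mahler} K. Mahler, \emph{On the approximation of $\pi$}, Indag. Math. \textbf{15} (1953), 30--42.

\bibitem{Mat} K. Matom\"aki, \emph{The distribution of $\alpha p$ modulo one}, Math. Proc. Cambridge Philos. Soc. \textbf{147} (2009), 267--283.

\bibitem{MPPTW} K. Matom\"aki, M. Pandey, J. Pliego, J. Ter\"av\"ainen and M. Wang, \emph{Higher order uniformity of the primes and cancellation of the M\"obius function in shorter intervals}, arXiv:2610.09567.

\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi \textbf{11} (2023), e29.

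\bibitem{Schmidt} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. \textbf{125} (1970), 189--201.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Vau} R. C. Vaughan, \emph{On the distribution of $\alpha p$ modulo $1$}, Mathematika \textbf{24} (1977), 135--141.

\bibitem{Vin} I. M. Vinogradov, \emph{The method of trigonometrical sums in the theory of numbers}, Interscience, 1954.

\end{thebibliography}

\end{document}
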